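\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{subclaim}[theorem]{Subclaim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cf}{\mathrm{cf}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\Refl}{\mathrm{Refl}}
\newcommand{\WRP}{\mathrm{WRP}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\X}{\mathcal{X}}

\begin{document}
\title{Reflection, narrow systems, and the tree property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tree property at the successor of a singular cardinal is usually verified by using elementary embeddings to find first a narrow subsystem of a given tree and then a branch through that subsystem. We show that it follows outright from stationary reflection. If $\mu$ is a singular strong limit cardinal of countable cofinality and any fewer than $\mu$ stationary subsets of $[\mu^+]^\omega$ reflect simultaneously, then there are no $\mu^+$-Aronszajn trees. For such $\mu$, the Weak Reflection Principle, and hence Martin's Maximum, already implies that every $\mu^+$-tree has a narrow subsystem. In the other direction, we prove that, for every singular $\mu$, weak square at $\mu$ yields a special $\mu^+$-tree with no narrow subsystem. This answers a question of Lambie-Hanson.
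\end{abstract}
\maketitle

\section{Introduction}

The tree property and stationary reflection are two of the basic compactness properties that the successor of a singular cardinal can have. Magidor and Shelah \cite{ms} showed that $\mu^+$ has the tree property when $\mu$ is a singular limit of strongly compact cardinals, and they obtained its consistency at $\aleph_{\omega+1}$. Further models were constructed by Sinapova \cite{sinapova} and Neeman \cite{neeman}. As Lambie-Hanson observes in \cite{lh}, all of these arguments have two parts: one finds a narrow subsystem of a given tree, and one shows that narrow systems have cofinal branches. The second assertion, the \emph{narrow system property}, is the subject of \cite{lh}. The first is less well understood. Lambie-Hanson asks whether weak square must produce a tree with no narrow subsystem, and Adkisson \cite{adkisson} has recently raised the general problem of deciding which trees have one.

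At successors of singular cardinals, the relationship between the tree property and reflection has mainly been studied as a problem of joint consistency, as in the work of Fontanella and Magidor \cite{fm}. Our main result, Theorem \ref{mainthm}, is an implication. It states that, \emph{if $\mu$ is a singular strong limit cardinal of countable cofinality and every family of fewer than $\mu$ stationary subsets of $[\mu^+]^\omega$ reflects simultaneously, then $\mu^+$ has the tree property}. The proof uses no forcing and no elementary embeddings. It also shows that the first part of the Magidor--Shelah argument needs only the reflection of one stationary set at a time. For example, if Martin's Maximum holds and $\aleph_\omega$ is strong limit, then every $\aleph_{\omega+1}$-tree has a narrow subsystem.

The closest earlier results are of two kinds. First, Cummings, Foreman, and Magidor \cite{cfm} derive a non-reflecting stationary subset of $[\mu^+]^\omega$ from $\square^*_\mu$ when $\cf(\mu) = \omega$, so reflection was known to rule out \emph{special} $\mu^+$-Aronszajn trees. Second, Sakai and Veli\v{c}kovi\'{c} \cite{sv} obtain tree properties at $\omega_2$ from reflection principles together with a fragment of Martin's Axiom, and Torres-P\'{e}rez and Wu \cite{tw} obtain the tree property at $\omega_2$ from a strong form of Chang's Conjecture and the failure of CH. From these last two papers we take the idea of considering countable sets that do not capture the predecessors of any node. At the successor of a singular cardinal, new arguments are needed both to show that there are stationarily many such sets and to use their reflection, since a set at which they reflect can be much smaller than a level of the tree.

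The paper is arranged as follows. Section \ref{prelimSect} contains the definitions and some simple observations about reflection. In Section \ref{countableSect}, we show that reflection produces branches through systems of countable width, and through some slightly more general objects. In Section \ref{stationarySect}, which is the core of the paper, we construct stationary sets from $\mu^+$-trees. In Section \ref{treeSect}, we deduce the main theorem and discuss its hypotheses. In Section \ref{squareSect}, we answer Lambie-Hanson's question about weak square, for every singular cardinal and with no assumption on cardinal arithmetic. We close with some questions.

For undefined notions, see \cite{jech}. If $X$ is a set of ordinals, then $\otp(X)$ is its order type, $\cf(X)$ is the cofinality of $\otp(X)$, and $\cl(X)$ consists of $X$ together with its limit points below $\sup(X)$. We write $S^\lambda_\kappa$ for $\{\alpha < \lambda \mid \cf(\alpha) = \kappa\}$. Level $\alpha$ of a tree $T$ is denoted $T_\alpha$. If $t \in T$ has height at least $\alpha$, then $t \rest \alpha$ is the node of $T_\alpha$ that is $\leq_T t$, and, if $A$ is a set of such nodes, then $A \rest \alpha = \{t \rest \alpha \mid t \in A\}$. Trees need not have a unique root.

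\section{Narrow subsystems and reflection} \label{prelimSect}

\begin{definition}
Let $\mu$ be a singular cardinal, and let $T$ be a $\mu^+$-tree. A \emph{narrow subsystem} of $T$ is a sequence $\langle A_\alpha \mid \alpha \in I \rangle$ such that:
\begin{enumerate}
\item $I$ is unbounded in $\mu^+$;
\item for some cardinal $\theta < \mu$, each $A_\alpha$ is a subset of $T_\alpha$ of size at most $\theta$;
\item for all $\alpha < \beta$ in $I$, $A_\alpha \cap (A_\beta \rest \alpha) \neq \emptyset$.
\end{enumerate}
\end{definition}

\begin{remark} \label{alllevels}
Given a narrow subsystem, we obtain one with $I = \mu^+$ by using the sets $A_{\min(I \setminus \alpha)} \rest \alpha$. Narrow subsystems are thus essentially the ascending paths of width less than $\mu$ studied by L\"{u}cke \cite{lucke}. In \cite{lh}, the sets $A_\alpha$ are required to be initial segments of fixed enumerations of the levels. A tree with no narrow subsystem in our sense does not admit a narrow system in that sense, however its levels are enumerated.
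\end{remark}

For the rest of this section, $\lambda \geq \omega_2$ is a regular cardinal. Recall that $\X \subseteq [\lambda]^\omega$ is stationary iff, for every $F : [\lambda]^{<\omega} \rightarrow \lambda$, some element of $\X$ is closed under $F$.

\begin{definition}
A set $\X \subseteq [\lambda]^\omega$ \emph{reflects at} $X$ if $X \subseteq \lambda$, $\omega < |X| < \lambda$, and $\X \cap [X]^\omega$ is stationary in $[X]^\omega$.
\begin{enumerate}
\item $\Refl({<}\mu, [\lambda]^\omega)$ asserts that, for every family of fewer than $\mu$ stationary subsets of $[\lambda]^\omega$, there is an $X$ at which all of them reflect.
\item The \emph{Weak Reflection Principle} $\WRP(\lambda)$ asserts that every stationary subset of $[\lambda]^\omega$ reflects at some $X$ such that $|X| = \omega_1 \subseteq X$.
\end{enumerate}
\end{definition}

Martin's Maximum implies $\WRP(\lambda)$ for all $\lambda$ (see \cite{fms}). Neither of the two principles says anything explicit about $\cf(X)$. In order to control this cofinality, we record a feature of the stationary sets that we will construct.

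\begin{definition}
A set $\X \subseteq [\lambda]^\omega$ is \emph{rich} if its elements have no maximum and, for every $F : [\lambda]^{<\omega} \rightarrow \lambda$, there are $\epsilon < \omega_1$ and a club $E \subseteq \lambda$ with the following property: for every $\delta \in E \cap S^\lambda_\omega$, there is $x \in \X$, closed under $F$, such that $\sup(x) = \delta$ and $x \cap \omega_1 \subseteq \epsilon$.
\end{definition}

Rich sets are clearly stationary. Both parts of the next lemma use standard devices.

\begin{lemma} \label{coflemma}
\leavevmode
\begin{enumerate}
\item If $\WRP(\lambda)$ holds, then every rich set reflects at some $X$ with $\cf(X) > \omega$.
\item Suppose $\Refl({<}\mu, [\lambda]^\omega)$ holds and $\theta$ is an infinite cardinal with $\theta^+ < \mu \leq \lambda$. Then any $\theta$ stationary subsets of $[\lambda]^\omega$ reflect simultaneously at some $X$ with $\cf(X) > \theta$.
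\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\X$ be rich, and fix $h : S^\lambda_\omega \rightarrow \omega_1$ taking each value stationarily often. Then $\{x \in \X \mid x \cap \omega_1 \subseteq h(\sup(x))\}$ is stationary, so it reflects at some $X \supseteq \omega_1$. Since the elements of $\X$ have no maximum, neither does $X$. If $\cf(X) = \omega$, then club many $x \in [X]^\omega$ are cofinal in $X$ and have $h(\sup(X))$ as an element, which is a contradiction.

For (2), let $\langle S_i \mid i < \theta^+ \rangle$ be pairwise disjoint stationary subsets of $S^\lambda_\omega$. For each $i$, add to the given family the stationary set of all $x \in [\lambda]^\omega$ such that $x$ has no maximum and $\sup(x) \in S_i$. Suppose the enlarged family reflects at $X$. Again $X$ has no maximum. If $\cf(X) = \omega$, then $\sup(X)$ belongs to every $S_i$, which is impossible. Thus $\cf(X) > \omega$, and every club in $\sup(X)$ meets every $S_i$, so $\cf(X) \geq \theta^+$.
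\end{proof}

Our constructions of rich sets all begin in the same way. Given $F : [\lambda]^{<\omega} \rightarrow \lambda$, an \emph{$F$-sequence with bound $\epsilon < \omega_1$} is a sequence $\langle x_\beta \mid \beta \in S \rangle$ such that $S \subseteq S^\lambda_\omega$ is stationary and each $x_\beta$ is a countable cofinal subset of $\beta$ that is closed under $F$ and satisfies $x_\beta \cap \omega_1 \subseteq \epsilon$. Since $\lambda > \omega_1$, there is such a sequence for every $F$.

\section{Systems of countable width} \label{countableSect}

In this section, $\lambda \geq \omega_2$ is again regular. We will need to find branches through objects in which two given levels need not be related to one another.

\begin{definition}
A \emph{weak $\lambda$-system} is a strict partial order $(A, <_A)$, together with a decomposition of $A$ into disjoint countable levels $\langle A_\gamma \mid \gamma < \lambda \rangle$, such that:
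\begin{enumerate}
\item if $u \in A_\gamma$, $v \in A_{\gamma'}$, and $u <_A v$, then $\gamma < \gamma'$;
\item the predecessors of each node form a chain;
\item for every $\eta < \lambda$ of uncountable cofinality, there are a club $C \subseteq \eta$ and countably many chains whose union meets $A_\gamma$ for every $\gamma \in C$.
\end{enumerate}
A \emph{cofinal branch} is a chain meeting unboundedly many levels. A \emph{weak subsystem} of a $\lambda$-tree $T$ is a weak $\lambda$-system in which $A_\gamma \subseteq T_\gamma$ for all $\gamma$ and the order is that of $T$.
\end{definition}

We use the following theorem of Kurepa (see \cite[Proposition 7.9]{kanamori}).

\begin{fact} \label{kurepa}
If $\lambda \geq \omega_2$ is regular, then every tree of height $\lambda$ with countable levels has a cofinal branch.
\end{fact}

\begin{theorem} \label{countablethm}
Suppose there is a weak $\lambda$-system with no cofinal branch. Then there is a rich subset of $[\lambda]^\omega$ that does not reflect at any $X$ with $\cf(X) > \omega$.
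\end{theorem}

\begin{proof}
Let $A$ be such a system. Let $\mathcal{Y}$ be the set of $x \in [\lambda]^\omega$ such that $x$ has no maximum and, for every $u \in A_{\sup(x)}$, the set
\[
\{\xi \in \cl(x) \mid u \text{ has a predecessor in } A_\xi\}
\]
is bounded below $\sup(x)$.

\begin{claim}
$\mathcal{Y}$ does not reflect at any $X$ with $\cf(X) > \omega$.
\end{claim}

\begin{proof}
Let $\eta = \sup(X) < \lambda$, and let $C$ and $\langle b_k \mid k < \omega \rangle$ be a club and chains as in clause (3). Let $C_k$ be the set of $\gamma \in C \cap S^\lambda_\omega$ such that $\gamma$ is a limit point of $X$ and $b_k \cap A_\gamma \neq \emptyset$. Club many $x \in [X]^\omega$ satisfy the following:
\begin{itemize}
\item $x$ has no maximum and $\sup(x) \in C$;
\item if $C_k$ is bounded in $\eta$, then $\sup(C_k) < \sup(x)$;
\item if $C_k$ is unbounded in $\eta$, then $\cl(x) \cap C_k$ is unbounded in $\sup(x)$.
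\end{itemize}
To arrange the last item, assign to each $\xi \in X$ a countable $z \subseteq X$ such that $\cl(z)$ meets $C_k \setminus \xi$, and require $x$ to be closed under this assignment.

For such an $x$, we have $\sup(x) \in C_k$ for some $k$, and this $C_k$ must be unbounded in $\eta$. The node of $b_k$ on level $\sup(x)$ then witnesses that $x \notin \mathcal{Y}$.
\end{proof}

It remains to show that $\mathcal{Y}$ is rich. Fix $F$ and an $F$-sequence $\langle x_\beta \mid \beta \in S \rangle$ with bound $\epsilon$. Say that $\beta \in S$ \emph{covers} $v \in A$ if $v$ lies below some node whose level is in $\cl(x_\beta)$. For stationary $S' \subseteq S$, let $U(S')$ be the set of nodes that are covered by all but non-stationarily many $\beta \in S'$.

\begin{claim} \label{unavoidable}
For every stationary $S' \subseteq S$, $|U(S')| < \lambda$.
\end{claim}

\begin{proof}
Any $\aleph_1$ nodes of $U(S')$ are covered by a single $\beta$. As $\cl(x_\beta)$ and the levels of $A$ are countable, two of these nodes lie below a common node and are therefore comparable. Thus $(U(S'), <_A)$ is a tree all of whose antichains are countable. If it had size $\lambda$, then it would have height $\lambda$, and Fact \ref{kurepa} would give a cofinal branch through $A$.
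\end{proof}

Let $\Theta$ be a sufficiently large regular cardinal. Let $N \prec H(\Theta)$ contain $A$, its levels, $F$, and the $F$-sequence, and suppose that $\delta = N \cap \lambda$ is an element of $S^\lambda_\omega$. All but non-stationarily many elements of $S^\lambda_\omega$ have this form. Starting from $S_0 = S$ and $a_0 = \emptyset$, we build a decreasing sequence of stationary sets $S_n \in N$ and an increasing sequence of finite sets $a_n \subseteq \delta$ such that $a_n \subseteq x_\beta$ for all $\beta \in S_n$. At the end we let $x = \bigcup_{n < \omega} a_n$. Each step performs one of the following tasks.
\begin{enumerate}
\item[(i)] Given $b \subseteq a_n$, add $F(b)$ to $a_n$.
\item[(ii)] Given $\alpha < \delta$, use Fodor's lemma in $N$ to shrink $S_n$ so that $\min(x_\beta \setminus \alpha)$ is defined and constant, and add its value to $a_n$.
\item[(iii)] Given $\xi \in a_n$, shrink $S_n$ so that $\sup(x_\beta \cap \xi)$ has a constant value $\sigma_\xi$ and is attained either for all $\beta$ or for none. In the first case, add $\sigma_\xi$ to $a_n$.
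\item[(iv)] Given $u \in A_\delta$ with predecessors on unboundedly many levels below $\delta$, choose $v_u <_A u$ with $v_u \notin U(S_n)$, and remove from $S_n$ all $\beta$ that cover $v_u$.
\end{enumerate}
Task (iv) can be performed because, by Claim \ref{unavoidable} and elementarity, the levels met by $U(S_n)$ are bounded below $\delta$. The levels of $A$ are countable, so $v_u \in N$, and the resulting stationary set is in $N$.

By bookkeeping, we perform (i) for all finite $b \subseteq x$, (ii) for all $\alpha$ in a countable cofinal subset of $\delta$, (iii) for all $\xi \in x$, and (iv) for all relevant $u$. If the supremum in an instance of (iii) is positive and not attained, then $\cf(\sigma_\xi) = \omega$, and we afterwards also perform (ii) for all $\alpha$ in a countable cofinal subset of $\sigma_\xi$.

The set $x$ is closed under $F$ and cofinal in $\delta$, and $x \cap \omega_1 \subseteq \epsilon$. Moreover, $\sup(x \cap \xi) = \sigma_\xi$ for all $\xi \in x$. It follows that, for each $\zeta \in \cl(x)$, there is $n$ such that $\zeta \in \cl(x_\beta)$ for all $\beta \in S_n$. Indeed, this is clear if $\zeta \in x$, and otherwise $\zeta = \sigma_\xi$ for $\xi = \min(x \setminus \zeta)$.

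Suppose that $u$ is as in (iv) and has a predecessor $w \in A_\zeta$, where $\zeta \in \cl(x)$ is above the level of $v_u$. Then $v_u <_A w$. Thus, for large $n$, every $\beta \in S_n$ covers $v_u$, contrary to (iv). Therefore $x \in \mathcal{Y}$.
\end{proof}

The conclusion of the next corollary is derived from PFA in \cite[Section 10]{lh}.

\begin{corollary}
If $\WRP(\lambda)$ holds, then every $\lambda$-system of countable width, in the sense of \cite{lh}, has a cofinal branch.
\end{corollary}

\begin{proof}
By \cite[Proposition 2.6]{lh} and re-indexing, it is enough to consider systems with a single relation and with levels indexed by all of $\lambda$. Such a system is a weak $\lambda$-system: the sets of predecessors of the nodes on level $\eta$ witness clause (3). Now apply Theorem \ref{countablethm} and Lemma \ref{coflemma}(1).
\end{proof}

\section{Stationary sets from trees} \label{stationarySect}

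Throughout this section, $\mu$ is a singular strong limit cardinal of countable cofinality, $\lambda = \mu^+$, and $\langle \mu_n \mid n < \omega \rangle$ is an increasing sequence of infinite cardinals cofinal in $\mu$. The assumption that $\mu$ is strong limit enters only through the following lemma. It serves as a substitute for the $\Delta$-system lemma, which fails at $\lambda$ even for countable sets.

\begin{lemma} \label{limitlemma}
Suppose $S \subseteq \lambda$, $\theta < \mu$, and $\langle K_\beta \mid \beta \in S \rangle$ is a sequence of sets of size at most $\theta$. Then there is a club $C \subseteq \lambda$ such that, for every $\beta \in S \cap C$ and every set $D$ with $|D| < \mu$ and $D \cap K_\beta = \emptyset$, the set $\{\beta' \in S \mid K_{\beta'} \cap D = \emptyset\}$ is stationary.
\end{lemma}

\begin{proof}
Suppose not. Then there are a stationary $S' \subseteq S$, an infinite cardinal $\nu$ with $\theta \leq \nu < \mu$, and, for each $\beta \in S'$, a set $D_\beta$ and a club $C_\beta$ such that $|D_\beta| \leq \nu$, $D_\beta \cap K_\beta = \emptyset$, and $D_\beta$ meets $K_{\beta'}$ for all $\beta' \in S \cap C_\beta$.

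Since $(2^\nu)^+ < \lambda$, we can choose $Z \subseteq S'$ of order type $(2^\nu)^+$ such that $\beta' \in C_\beta$ whenever $\beta < \beta'$ are in $Z$. By the $\Delta$-system lemma at $(2^\nu)^+$, we may assume that $\langle K_\beta \mid \beta \in Z \rangle$ is a $\Delta$-system with root $R$. Let $\beta = \min(Z)$. Then $D_\beta \cap R = \emptyset$, so $D_\beta$ meets each of the pairwise disjoint sets $K_{\beta'} \setminus R$ for $\beta' \in Z \setminus \{\beta\}$. This contradicts $|D_\beta| \leq \nu$.
\end{proof}

Now fix a $\lambda$-tree $T$, and write each level as an increasing union $T_\xi = \bigcup_{n < \omega} T^n_\xi$ with $|T^n_\xi| \leq \mu_n$.

\begin{definition}
An \emph{array} in $T$ is a matrix $P = \langle P^n_\xi \mid n < \omega, \ \xi < \lambda \rangle$ such that $P^n_\xi \subseteq P^{n+1}_\xi \subseteq T_\xi$ and $|P^n_\xi| \leq \mu_n$. For an array $P$, let $\X(P)$ be the set of $x \in [\lambda]^\omega$ such that $x$ has no maximum and, for all $t \in T_{\sup(x)}$ and $n < \omega$, the set $\{\xi \in x \mid t \rest \xi \in P^n_\xi\}$ is bounded below $\sup(x)$.
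\end{definition}

\begin{lemma} \label{nonrefl}
Suppose $P$ is an array, $X$ is a bounded subset of $\lambda$ with $\cf(X) > \omega$, and there are $t \in T_{\sup(X)}$ and $n < \omega$ such that $Y = \{\xi \in X \mid t \rest \xi \in P^n_\xi\}$ is cofinal in $X$. Then $\X(P)$ does not reflect at $X$.
\end{lemma}

\begin{proof}
For club many $x \in [X]^\omega$, $x \cap Y$ is cofinal in $x$. For such $x$, the node $t \rest \sup(x)$ witnesses that $x \notin \X(P)$.
\end{proof}

\begin{theorem} \label{richthm}
Let $P$ be an array in $T$, and suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $T$ has no narrow subsystem;
\item[(b)] $T$ has no weak subsystem, and every $P^n_\xi$ is countable.
\end{enumerate}
Then $\X(P)$ is rich.
\end{theorem}

We will build a set $x$ with supremum $\delta$ in $\omega$ steps. At step $n$, we choose a level $\gamma_n$ and promise that, for all $\xi \in x \setminus \gamma_n$, no node of $P^n_\xi$ extends a node of $T^n_\delta \rest \gamma_n$. Lemma \ref{limitlemma} is what allows us to keep these promises as further ordinals are added to $x$.

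\begin{proof}
Fix $F$ and an $F$-sequence $\langle x_\beta \mid \beta \in S \rangle$ with bound $\epsilon$. For $\beta \in S$, $n < \omega$, and $\gamma < \lambda$, let
\[
K_\beta(n, \gamma) = \bigcup \{P^n_\xi \rest \gamma \mid \xi \in x_\beta \setminus \gamma\}.
\]
This is a subset of $T_\gamma$ of size at most $\mu_n$, and it is countable in case (b). If $\alpha \leq \gamma$, then $K_\beta(n, \gamma) \rest \alpha \subseteq K_\beta(n, \alpha)$. For finite $g \subseteq \omega \times \lambda$, let
\[
K_\beta(g) = \bigcup_{(n, \gamma) \in g} \{n\} \times K_\beta(n, \gamma).
\]

For finite sets $a \subseteq \lambda$ and $g \subseteq \omega \times \lambda$, let $C_{a,g}$ be the club obtained by applying Lemma \ref{limitlemma} to $\langle K_\beta(g) \mid \beta \in S, \ a \subseteq x_\beta \rangle$. Let $S^*$ be the set of $\beta \in S$ that lie in $C_{a,g}$ whenever $a \subseteq \beta$ and $g \subseteq \omega \times \beta$. By normality, $S \setminus S^*$ is non-stationary.

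A \emph{position} is a triple $p = (\beta, a, g)$ such that $\beta \in S^*$, $a$ is a finite subset of $x_\beta$, and $g$ is a finite subset of $\omega \times \beta$. A set $D$ is \emph{allowed} for $p$ if $|D| < \mu$ and $D \cap K_\beta(g) = \emptyset$. By the choice of $S^*$, if $D$ is allowed for $p$, then
\[
S(p, D) = \{\beta' \in S^* \setminus \beta \mid a \subseteq x_{\beta'} \text{ and } K_{\beta'}(g) \cap D = \emptyset\}
\]
is stationary.

A \emph{block} for $p$ is a set $Z \subseteq S(p, \emptyset)$ such that the sets $K_{\beta'}(g) \setminus K_\beta(g)$, for $\beta' \in Z$, are pairwise disjoint. We call these sets the \emph{petals} of $Z$. There are blocks of any size less than $\mu$ above any given ordinal below $\lambda$: choose the elements in increasing order, each time from $S(p, D)$, where $D$ is the union of the previous petals. If $Z$ is a block for $p$, $D$ is allowed for $p$, and $|D| < |Z|$, then $D$ misses some petal, so $Z \cap S(p, D) \neq \emptyset$.

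\begin{claim} \label{stepclaim}
Let $p = (\beta, a, g)$ be a position, let $n < \omega$, and let $\eta < \lambda$. There is a club $E(p, n, \eta) \subseteq \lambda$ such that, for every $\delta \in E(p, n, \eta)$ and every $D$ of size at most $\mu_n$ that is allowed for $p$, there are $\gamma$ and $\beta' \in S(p, D)$ satisfying
\[
\eta \leq \gamma < \beta' < \delta \quad \text{and} \quad K_{\beta'}(n, \gamma) \cap (T^n_\delta \rest \gamma) = \emptyset.
\]
\end{claim}

\begin{proof}
Assume first that (a) holds. For each $\gamma \in [\eta, \lambda)$, let $Z_\gamma$ be a block for $p$ of size $\mu_n^+$ with $\min(Z_\gamma) > \gamma$, and let $A_\gamma = \bigcup_{\beta' \in Z_\gamma} K_{\beta'}(n, \gamma)$. Then $|A_\gamma| \leq \mu_n^+$. Let
\[
I = \{\delta \in (\eta, \lambda) \mid A_\gamma \cap (T^n_\delta \rest \gamma) \neq \emptyset \text{ for all } \gamma \in [\eta, \delta)\}.
\]
If $I$ were unbounded, then $\langle A_\delta \cup T^n_\delta \mid \delta \in I \rangle$ would be a narrow subsystem of $T$. Thus $I$ is bounded. Let $E(p, n, \eta)$ be the set of $\delta > \max(\eta, \sup(I))$ such that $Z_\gamma \subseteq \delta$ for all $\gamma \in [\eta, \delta)$. Given $\delta$ and $D$, choose $\gamma$ witnessing that $\delta \notin I$, and then choose $\beta' \in Z_\gamma \cap S(p, D)$. These are as required.

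Now assume that (b) holds.

\begin{subclaim}
There is $\gamma \in [\eta, \lambda)$ such that, whenever $B \subseteq T_\gamma$, $D$ is allowed for $p$, and $|B|, |D| \leq \mu_n$, there is $\beta' \in S(p, D)$ above $\gamma$ with $K_{\beta'}(n, \gamma) \cap B = \emptyset$.
\end{subclaim}

\begin{proof}
Suppose not, and, for each $\gamma \in [\eta, \lambda)$, let $B_\gamma$ and $D_\gamma$ be a counterexample. Discarding irrelevant elements, we may assume that $D_\gamma \subseteq \bigcup_{(m, \zeta) \in g} \{m\} \times T_\zeta$. We will produce a weak subsystem of $T$.

If $\gamma > \eta$ has cofinality $\mu_n^+$, then there is $\alpha < \gamma$ such that any two nodes of $B_\gamma$ with the same predecessor on level $\alpha$ have the same predecessors on all levels below $\gamma$. By Fodor's lemma, a single $\alpha$ works for all $\gamma$ in an unbounded set $I \subseteq \lambda$. Let $Z$ be a block for $p$ of size $\mu_n^+$ with $\min(Z) > \alpha$. Each $S(p, D_\gamma)$ meets $Z$, so, after shrinking $I$, we may fix $\beta^* \in Z$ that belongs to $S(p, D_\gamma)$ for all $\gamma \in I$.

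Consider the position $p^* = (\beta^*, a, g \cup \{(n, \alpha)\})$ and the countable set $L = K_{\beta^*}(n, \alpha)$. For each $\gamma \in I$, the set
\[
D^*_\gamma = D_\gamma \cup \big(\{n\} \times ((B_\gamma \rest \alpha) \setminus L)\big)
\]
is allowed for $p^*$ and has size at most $\mu_n$. For $\xi < \lambda$, let $\gamma(\xi) = \min(I \setminus (\xi + 1))$ and
\[
A_\xi = \{t \rest \xi \mid t \in B_{\gamma(\xi)} \text{ and } t \rest \alpha \in L\}.
\]
By the choice of $\alpha$, the node $t \rest \xi$ here is determined by $t \rest \alpha$, so $A_\xi$ is countable.

Let $C \subseteq \lambda$ have size less than $\mu$. Then $D = \bigcup_{\xi \in C} D^*_{\gamma(\xi)}$ is allowed for $p^*$, so there is $\beta' \in S(p^*, D)$ above $\gamma(\xi)$ for all $\xi \in C$. Fix $\xi \in C$, and write $\gamma = \gamma(\xi)$. Since $\beta' \in S(p, D_\gamma)$, there is $t \in K_{\beta'}(n, \gamma) \cap B_\gamma$. Then $t \rest \alpha \in K_{\beta'}(n, \alpha)$, so $(n, t \rest \alpha) \notin D^*_\gamma$, and hence $t \rest \alpha \in L$. Thus $t \rest \xi$ is an element of $A_\xi$ lying below a node of the countable set $\bigcup_{\zeta \in x_{\beta'}} P^n_\zeta$.

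We have shown that there are countably many chains whose union meets $A_\xi$ for all $\xi \in C$. As $\mu$ is singular, every limit ordinal below $\lambda$ has a club subset of size less than $\mu$. Therefore $\langle A_\xi \mid \xi < \lambda \rangle$ is a weak subsystem of $T$, contradicting (b).
\end{proof}

Fix $\gamma$ as in the subclaim. Applying the subclaim $\mu_n^+$ times, we obtain a block $Z$ for $p$ of size $\mu_n^+$, with $\min(Z) > \gamma$, such that the sets $K_{\beta'}(n, \gamma)$ for $\beta' \in Z$ are also pairwise disjoint. In detail, at each stage we let $D$ be the union of the previous petals and $B$ the union of the previous sets $K_{\beta'}(n, \gamma)$. Both are unions of at most $\mu_n$ countable sets. (Should the same $\beta'$ be chosen twice, its petal and $K_{\beta'}(n, \gamma)$ are both empty. In that event, $\gamma$ and $\beta'$ witness the claim for all $D$ and all $\delta > \beta'$, and we are done.)

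Let $E(p, n, \eta) = \lambda \setminus (\sup(Z) + 1)$. Given $\delta$ and $D$, each element of $D$ and each element of $T^n_\delta \rest \gamma$ disqualifies at most one $\beta' \in Z$. There are at most $\mu_n$ such elements, so some $\beta' \in Z$ is as required.
\end{proof}

There are fewer than $\lambda$ positions with any given first coordinate. We can therefore find a club $E \subseteq \lambda \setminus (\min(S^*) + 1)$ such that each $\delta \in E$ belongs to $E(p, n, \eta)$ whenever $n < \omega$, $\eta < \delta$, and the first coordinate of $p$ is less than $\delta$. Fix $\delta \in E \cap S^\lambda_\omega$ and a sequence $\langle \delta_n \mid n < \omega \rangle$ cofinal in $\delta$.

We recursively define positions $p_n = (\beta_n, a_n, g_n)$ and ordinals $\gamma_n < \delta$ so that $\beta_n < \delta$, $g_n = \{(m, \gamma_m) \mid m < n\}$, and the set
\[
D_n = \bigcup_{m < n} \{m\} \times (T^m_\delta \rest \gamma_m)
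\]
is allowed for $p_n$. Let $p_0 = (\min(S^*), \emptyset, \emptyset)$. Given $p_n$, use Claim \ref{stepclaim} to find $\gamma_n$ and $\beta_{n+1} \in S(p_n, D_n)$ such that $\delta_n \leq \gamma_n < \beta_{n+1} < \delta$ and $K_{\beta_{n+1}}(n, \gamma_n) \cap (T^n_\delta \rest \gamma_n) = \emptyset$. Let
\[
a_{n+1} = a_n \cup \{F(b) \mid b \subseteq a_n\} \cup \{\min(x_{\beta_{n+1}} \setminus \gamma_n)\}.
\]
This is a finite subset of $x_{\beta_{n+1}}$, so $p_{n+1}$ is a position, and $D_{n+1}$ is allowed for it.

Let $x = \bigcup_{n < \omega} a_n$. Then $x$ is closed under $F$ and cofinal in $\delta$, and $x \cap \omega_1 \subseteq \epsilon$. To see that $x \in \X(P)$, fix $t \in T_\delta$ and $k < \omega$, and choose $n \geq k$ with $t \in T^n_\delta$. Suppose that $\xi \in x \setminus \gamma_n$ and $t \rest \xi \in P^k_\xi$. Choose $m > n$ with $\xi \in a_m$. Then $\xi \in x_{\beta_m}$ and $t \rest \xi \in P^n_\xi$, so $(n, t \rest \gamma_n) \in K_{\beta_m}(g_m) \cap D_m$. This contradicts the fact that $D_m$ is allowed for $p_m$. Hence $\{\xi \in x \mid t \rest \xi \in P^k_\xi\} \subseteq \gamma_n$.
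\end{proof}

\section{Reflection and the tree property} \label{treeSect}

We begin with the first part of the Magidor--Shelah argument.

\begin{theorem} \label{narrowthm}
Let $\mu$ be a singular strong limit cardinal of countable cofinality. If there is a $\mu^+$-tree with no narrow subsystem, then there is a rich subset of $[\mu^+]^\omega$ that does not reflect at any $X$ with $\cf(X) > \omega$. In particular, $\WRP(\mu^+)$ implies that every $\mu^+$-tree has a narrow subsystem.
\end{theorem}

\begin{proof}
Let $T$ be such a tree. In the notation of Section \ref{stationarySect}, define an array by $P^n_\xi = T^n_\xi$. By case (a) of Theorem \ref{richthm}, $\X(P)$ is rich. Suppose $X \subseteq \mu^+$ is bounded and $\cf(X) > \omega$, and let $t \in T_{\sup(X)}$. For each $\xi \in X$, there is $n$ with $t \rest \xi \in T^n_\xi$, and a single $n$ works for cofinally many $\xi \in X$. By Lemma \ref{nonrefl}, $\X(P)$ does not reflect at $X$. The last assertion follows from Lemma \ref{coflemma}(1).
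\end{proof}

Recall from \cite{lh} that $NSP(\mu^+)$ asserts that every narrow system of height $\mu^+$ has a cofinal branch. It is shown there that $NSP(\aleph_{\omega+1})$ is consistent with $\square_{\aleph_\omega, <\aleph_\omega}$, and so does not by itself imply the tree property.

\begin{corollary}
Suppose Martin's Maximum holds and $\mu$ is a singular strong limit cardinal of countable cofinality. Then every $\mu^+$-tree has a narrow subsystem. Consequently, if $NSP(\mu^+)$ also holds, then $\mu^+$ has the tree property.
\end{corollary}

With simultaneous reflection, no assumption about narrow systems is needed.

\begin{theorem} \label{mainthm}
Suppose $\mu$ is a singular strong limit cardinal of countable cofinality and $\Refl({<}\mu, [\mu^+]^\omega)$ holds. Then $\mu^+$ has the tree property.
\end{theorem}

\begin{proof}
Let $\lambda = \mu^+$, and suppose for a contradiction that $T$ is a $\lambda$-Aronszajn tree. By Lemma \ref{coflemma}(2), every stationary subset of $[\lambda]^\omega$ reflects at a set of uncountable cofinality. This has two consequences. First, $T$ has no weak subsystem, since such a subsystem would have no cofinal branch and Theorem \ref{countablethm} would apply to it. Second, by Theorem \ref{narrowthm} and Remark \ref{alllevels}, $T$ has a narrow subsystem $\langle A_\xi \mid \xi < \lambda \rangle$.

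Fix an infinite cardinal $\theta < \mu$ and enumerations $A_\xi = \{u_{\xi, i} \mid i < \theta\}$, possibly with repetitions. For $i < \theta$, let $P_i$ be the array whose entries on level $\xi$ are all equal to $\{u_{\xi, i}\}$. By case (b) of Theorem \ref{richthm}, each $\X(P_i)$ is stationary. By Lemma \ref{coflemma}(2), there is $X$ with $\cf(X) > \theta$ at which all of these sets reflect.

For each $\xi \in X$, there are $t \in A_{\sup(X)}$ and $i < \theta$ such that $t \rest \xi = u_{\xi, i}$. Since $\cf(X) > \theta$, a single pair $(t, i)$ works for cofinally many $\xi \in X$. By Lemma \ref{nonrefl}, $\X(P_i)$ does not reflect at $X$, which is a contradiction.
\end{proof}

For completeness, we include the standard verification that the hypotheses of Theorem \ref{mainthm} are consistent, also when $\mu = \aleph_\omega$.

\begin{proposition} \label{conprop}
Let $\langle \kappa_n \mid n < \omega \rangle$ be an increasing sequence of supercompact cardinals with supremum $\mu$. Let $G$ be generic for the full-support iteration of $\mathrm{Coll}(\omega, {<}\kappa_0)$ followed by the posets $\mathrm{Coll}(\kappa_n, {<}\kappa_{n+1})$, so that $\mu = \aleph_\omega$ is strong limit in $V[G]$. Then $\Refl({<}\mu, [\mu^+]^\omega)$ holds both in $V$ and in $V[G]$.
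\end{proposition}

\begin{proof}
Let $W$ be $V$ or $V[G]$, let $\lambda = \mu^+$, and let $\langle \X_i \mid i < \theta \rangle \in W$ be stationary subsets of $[\lambda]^\omega$, where $\theta < \kappa_n$ and $n \geq 1$. In an extension of $W$ by countably closed forcing, there is an elementary embedding $j : W \rightarrow M$ with critical point $\kappa_n$ such that $j(\kappa_n) > \lambda$ and $j``\lambda \in M$. For $W = V$, this is supercompactness. For $W = V[G]$, such an embedding is constructed in the proof of \cite[Theorem 5.1]{lh}. Countably closed forcing preserves the stationarity of each $\X_i$, and $j``x = j(x) \in j(\X_i)$ for all $x \in \X_i$. Thus, in $M$, every $j(\X_i)$ reflects at $j``\lambda$, and the conclusion follows by elementarity.
\end{proof}

\begin{remark}
Two natural weakenings of the reflection hypothesis in Theorem \ref{mainthm} are not sufficient.
\begin{enumerate}
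\item Stationary subsets of $[\mu^+]^\omega$ cannot be replaced by stationary subsets of $S^{\mu^+}_\omega$. By \cite{cfm}, simultaneous reflection of fewer than $\aleph_\omega$ stationary subsets of $S^{\aleph_{\omega+1}}_\omega$ is consistent with $\square^*_{\aleph_\omega}$.
\item The number of sets cannot be bounded below $\mu$. Suppose the supercompactness of $\kappa < \mu$ is indestructible under $\kappa$-directed closed forcing, and add a $\square^{\mathrm{ind}}(\mu^+, \kappa)$-sequence as in \cite[Section 7]{lh}. In the extension, $\kappa$ is still supercompact, so $\Refl({<}\kappa, [\mu^+]^\omega)$ holds, but there is a $\mu^+$-Aronszajn tree (see \cite{lhl}).
\end{enumerate}
\end{remark}

\section{Weak square and narrow subsystems} \label{squareSect}

In this section, $\mu$ is an arbitrary singular cardinal, $\chi = \cf(\mu)$, and $\lambda = \mu^+$. We answer \cite[Question 11.2]{lh} by showing that $\square^*_\mu$ yields a $\lambda$-tree with no narrow subsystem. An arbitrary special tree will not do, since $\square_\mu$ implies that some special $\lambda$-tree has a narrow subsystem with levels of size $\chi$ (see \cite{lh2}). We instead add information from a scale to Todor\v{c}evi\'{c}'s tree of minimal walks \cite{todorcevic}.

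By a theorem of Shelah \cite{shelah}, there are an increasing sequence of regular cardinals $\langle \mu_j \mid j < \chi \rangle$, cofinal in $\mu$, with $\mu_0 > \chi$, and a sequence $\langle f_\alpha \mid \alpha < \lambda \rangle$ that is increasing and cofinal in $\prod_{j < \chi} \mu_j$ under eventual domination. Fix such sequences.

\begin{lemma} \label{scalelemma}
Suppose $k_0 < \chi$, $I \subseteq \lambda$ is unbounded, and $g_\alpha \in \prod_{k_0 \leq j < \chi} \mu_j$ for all $\alpha \in I$. Then there are $k \in [k_0, \chi)$ and $Z \in [I]^{\mu_k}$ such that $g_{\alpha'}(j) \leq f_\alpha(j)$ for all $\alpha' < \alpha$ in $Z$ and all $j \in [k, \chi)$.
\end{lemma}

\begin{proof}
Call $Z \subseteq I$ \emph{$k$-increasing} if it satisfies the inequalities in the conclusion. Suppose the lemma fails. Then, for each $k \in [k_0, \chi)$, we can add elements one at a time until we reach a $k$-increasing set $Z_k$, of size less than $\mu_k$, with no proper $k$-increasing end-extension. For $j \in [k_0, \chi)$, let
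\[
g(j) = \sup\{g_\alpha(j) \mid \alpha \in Z_k \text{ for some } k \in [k_0, j]\}.
\]
As $\mu_j$ is regular and greater than $\chi$, we have $g(j) < \mu_j$. Choose $\alpha \in I$ above all of the sets $Z_k$ such that $f_\alpha$ eventually dominates $g$, and choose $k \geq k_0$ such that $g(j) < f_\alpha(j)$ for all $j \geq k$. Then $Z_k \cup \{\alpha\}$ is $k$-increasing, which is a contradiction.
\end{proof}

\begin{theorem}
Suppose $\mu$ is singular and $\square^*_\mu$ holds. Then there is a special $\mu^+$-tree with no narrow subsystem.
\end{theorem}

\begin{proof}
Let $\langle \mathcal{C}_\beta \mid \beta < \lambda \rangle$ be a $\square^*_\mu$-sequence, and fix a club $e \subseteq \mu$ of order type $\chi$. For limit $\beta$, choose $C \in \mathcal{C}_\beta$. Let $C_\beta = C$ if $\otp(C) < \mu$, and let $C_\beta = \{\xi \in C \mid \otp(C \cap \xi) \in e\}$ otherwise. Let $C_0 = \emptyset$ and $C_{\beta+1} = \{\beta\}$. Then $\otp(C_\beta) < \mu$ for all $\beta$. Also, for each $\alpha < \lambda$, there are at most $\mu$ sets of the form $C_\beta \cap \alpha$, since, for $C$ as above, $C \cap \alpha$ is either finite or the union of a finite set and an element of $\bigcup_{\alpha' \leq \alpha} \mathcal{C}_{\alpha'}$.

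Let $i_\beta$ be the least $i$ with $\otp(C_\beta) < \mu_i$. By recursion on $\beta$, choose $h_\beta \in \prod_{j < \chi} \mu_j$ such that $h_\beta \geq f_\beta$ everywhere and $h_\beta(j) \geq h_\xi(j)$ for all $\xi \in C_\beta$ and $j \geq i_\beta$. Let $\ell_\beta = h_\beta(i_\beta)$.

For $\alpha < \beta < \lambda$, the walk from $\beta$ to $\alpha$ is the sequence $\beta = \beta_0 > \ldots > \beta_m = \alpha$ given by $\beta_{r+1} = \min(C_{\beta_r} \setminus \alpha)$. Define
\[
\rho(\alpha, \beta) = \langle (\otp(C_{\beta_r} \cap \alpha), i_{\beta_r}, \ell_{\beta_r}) \mid r < m \rangle.
\]
We call the pairs $(i_{\beta_r}, \ell_{\beta_r})$, for $r < m$, the \emph{labels} of $\rho(\alpha, \beta)$, and we call $\max_{r < m} i_{\beta_r}$ its \emph{index}.

\begin{claim} \label{walkclaim}
Let $\alpha < \beta < \lambda$.
\begin{enumerate}
\item The function $\rho(\cdot, \beta)$ is injective.
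\item If $\alpha$ is a limit ordinal, then, for all sufficiently large $\xi < \alpha$, every label of $\rho(\alpha, \beta)$ is a label of $\rho(\xi, \beta)$.
\item If $j$ is the index of $\rho(\alpha, \beta)$, then $\rho(\alpha, \beta)$ has a label $(j, \ell)$ with $\ell \geq f_\alpha(j)$.
\end{enumerate}
\end{claim}

\begin{proof}
For (1), the walk can be recovered from $\beta$ and the order types recorded in $\rho(\alpha, \beta)$. For (2), if $r < m - 1$, then $\alpha \notin C_{\beta_r}$, so $C_{\beta_r} \cap \alpha$ is bounded below $\alpha$. If $\xi < \alpha$ is above these finitely many sets, then the walk from $\beta$ to $\xi$ begins with $\beta_0, \ldots, \beta_{m-1}$. For (3), choose $r < m$ with $i_{\beta_r} = j$. By the maximality of $j$,
\[
\ell_{\beta_r} = h_{\beta_r}(j) \geq h_{\beta_{r+1}}(j) \geq \ldots \geq h_\alpha(j) \geq f_\alpha(j). \qedhere
\]
\end{proof}

Let $T$ be the tree, ordered by inclusion, whose level $\alpha$ consists of the restrictions to $\alpha + 1$ of the functions $\rho(\cdot, \beta)$ for $\alpha < \beta < \lambda$. Such a restriction is determined by the finite sequence $\langle (C_{\beta_r} \cap \alpha, i_{\beta_r}, \ell_{\beta_r}) \mid r < m \rangle$ computed along the walk from $\beta$ to $\alpha$. Indeed, for $\xi < \alpha$, the walk from $\beta$ to $\xi$ follows the walk to $\alpha$ until it reaches either $\alpha$ or the first $\beta_r$ for which $C_{\beta_r} \cap [\xi, \alpha) \neq \emptyset$, and in the latter case it steps to the least element of that set. Therefore $T$ is a $\lambda$-tree. The map sending $t \in T_\alpha$ to $t(\alpha)$ takes at most $\mu$ values and is injective on chains by Claim \ref{walkclaim}(1), so $T$ is special.

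Suppose for a contradiction that $\langle A_\alpha \mid \alpha < \lambda \rangle$ is a narrow subsystem of $T$, and let $\theta < \mu$ be an infinite cardinal bounding the sizes of its levels. By Claim \ref{walkclaim}(2), for each $\alpha \in S^\lambda_{\theta^+}$ there is $\eta < \alpha$ such that, for all $t \in A_\alpha$ and $\xi \in (\eta, \alpha)$, every label of $t(\alpha)$ is a label of $t(\xi)$. By Fodor's lemma, a single $\eta$ works for all $\alpha$ in an unbounded set $I \subseteq \lambda \setminus (\eta + 1)$.

Fix $k_0$ with $\mu_{k_0} > \theta$. For $\alpha \in I$ and $j \in [k_0, \chi)$, let
\[
g_\alpha(j) = \sup\{\ell + 1 \mid (j, \ell) \text{ is a label of } s(\alpha) \text{ for some } s \in A_\alpha\}.
\]
Then $g_\alpha(j) < \mu_j$. Let $k$ and $Z$ be given by Lemma \ref{scalelemma}, and let $\delta < \lambda$ be above $Z$. Since $|A_\delta| < \mu_k$ and $\mu_k$ is regular, there are $t \in A_\delta$ and $Z' \in [Z]^{\mu_k}$ such that $t$ has a predecessor in $A_\alpha$ for every $\alpha \in Z'$. Let $\alpha' = \min(Z')$.

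Consider any $\alpha \in Z' \setminus \{\alpha'\}$, and let $j$ be the index of $t(\alpha)$. By Claim \ref{walkclaim}(3), $t(\alpha)$ has a label $(j, \ell)$ with $\ell \geq f_\alpha(j)$. Since $\eta < \alpha' < \alpha$, this is also a label of $t(\alpha')$. If $j \geq k$, then $\ell < g_{\alpha'}(j) \leq f_\alpha(j) \leq \ell$, which is absurd. Thus $j < k$, and $t(\alpha)$ is a finite sequence from $\nu \times \chi \times \nu$, where $\nu = \sup_{i < k} \mu_i < \mu_k$. There are fewer than $\mu_k$ such sequences, whereas $t$ is injective and $|Z'| = \mu_k$. This contradiction completes the proof.
\end{proof}

\section{Open questions}

We do not know whether the cardinal arithmetic used in Lemma \ref{limitlemma} is needed for our main results.

\begin{question}
Do Theorems \ref{narrowthm} and \ref{mainthm} remain true if $\mu$ is not strong limit? In particular, does Martin's Maximum alone imply that every $\aleph_{\omega+1}$-tree has a narrow subsystem?
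\end{question}

The construction in Theorem \ref{richthm} has length $\cf(\mu) = \omega$, and we do not know how to continue it through a limit stage.

\begin{question}
Suppose $\mu$ is a singular strong limit cardinal of uncountable cofinality. Is there a consistent reflection principle for stationary subsets of $[\mu^+]^{\cf(\mu)}$ that implies the tree property at $\mu^+$?
\end{question}

Finally, Proposition \ref{conprop} uses the same large cardinals as \cite{sinapova} and \cite{neeman}, so our results do not lower the known upper bound for the consistency strength of the tree property.

\begin{question}
Can $\Refl({<}\aleph_\omega, [\aleph_{\omega+1}]^\omega)$, with $\aleph_\omega$ strong limit, be obtained from finitely many supercompact cardinals?
\end{question}

\end{document}
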